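\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}_n}
\newcommand{\Prob}{\mathbb{P}_n}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\nn}{\mathrm{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Tunnelling through a spectral gap]{The two-dimensional Coulomb gas: tunnelling through a spectral gap}
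\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Langevin dynamics of a planar Coulomb gas with $n$ particles, at a fixed inverse temperature $\beta>0$ and in a general external potential $Q$. We prove that the relaxation rate, i.e., the best constant in the Poincar\'e inequality for symmetric observables, equals $\exp(-\beta nd/2+O(n^{2/3}\log^3n))$. Here $d$ is the critical depth of the difference between $Q$ and its obstacle function. No regularity of the droplet is needed, and for $\beta\le2$ the error is $O(\log n)$. When the droplet has two components separated by a nondegenerate pass, we show for every $\beta$ that the number of particles in one component evolves as a birth-death chain with Kramers rates, and that this chain gives the relaxation rate up to a factor $1+o(1)$. For radially symmetric ensembles at $\beta=2$ the chain is explicit. Its invariant law is the discrete Gaussian found by Ameur, Charlier and Cronvall, and the Eyring--Kramers prefactor is a periodic function of the mean particle number.
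\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coulomb droplets with spectral gaps}
If the droplet of a planar Coulomb gas is disconnected, the number of particles in a given component stays random in the large $n$ limit. Ameur, Charlier and Cronvall \cite{ACC} computed its law for radially symmetric ensembles at $\beta=2$ and found a discrete Gaussian distribution.

That is a statement about equilibrium. For a moving gas to display these fluctuations, particles must actually cross the gap. One would like to know how often this happens, and whether the crossings are really the slowest process in the system. The second question is serious even for a connected droplet. The energy of the gas is far from convex, the gas is expected to crystallize at low temperature, and a priori there could be collective traps which have nothing to do with the shape of the droplet.

In this paper we answer both questions at every temperature. On the exponential scale, the relaxation time of the $n$-particle system turns out to be that of a \emph{single} particle in an effective potential given by the obstacle problem.

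\subsubsection{Class of potentials}
We write $dA=dx\,dy/\pi$ and $\Delta=\partial\bar\partial$, while $\nabla$ is the Euclidean gradient. Throughout, $Q$ is a real-valued $C^2$ function on $\C$ such that, for some $c_0>0$,
\begin{equation}\label{growth}
\langle\nabla Q(z),z/|z|\rangle\ge c_0(1+|\nabla Q(z)|)\qquad\text{for all large }|z|.
\end{equation}
For instance, $Q$ can be a polynomial whose leading homogeneous part is positive on the unit circle.

Let $\sigma$ be the equilibrium measure of $Q$ and let $S$ be its support, the droplet. By \cite{ST,HM}, $S$ is compact and $d\sigma=\Delta Q\,\1_S\,dA$. The obstacle function $\check Q$ differs by a constant from
$$V(z)=\int\log|z-w|^2\,d\sigma(w),$$
and the \emph{effective potential} $\zeta=Q-\check Q$ is nonnegative and vanishes on $S$.

\subsubsection{The gas and its dynamics}
The Coulomb gas is the probability measure $\Prob$ on $\C^n$ with density proportional to $e^{-\frac\beta2H_n}$, where
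$$H_n=\sum_{j\ne k}\log\frac1{|z_j-z_k|}+n\sum_jQ(z_j).$$
For a bounded Lipschitz function $F$ which is symmetric in $z_1,\ldots,z_n$ we put
$$\cE(F)=\frac1n\,\E\sum_j|\nabla_jF|^2,\qquad \lambda_n=\inf_F\frac{\cE(F)}{\Var F}.$$
The Langevin (or Dyson) dynamics of the unlabelled particles is the reversible diffusion associated with the closure of $\cE$. In terms of independent planar Brownian motions it is written
$$dz_j=\sqrt{2/n}\,dB_j-\frac\beta{2n}\nabla_jH_n\,dt.$$
Thus $\lambda_n$ is the gap in the spectrum of the generator. We call it the \emph{relaxation rate}, and keep the word ``gap'' for the droplet. The min-max values of $\cE$ are denoted $0=\lambda_{n,0}\le\lambda_{n,1}=\lambda_n\le\lambda_{n,2}\le\cdots$.

\subsubsection{The critical depth}
Let $\Xi(x,y)$ be the least $t$ for which $x$ and $y$ lie in the same component of $\{\zeta\le t\}$. Define
$$d=\max_{x\in\C}\,\max_{y\in S}\,(\Xi(x,y)-\zeta(x)),\qquad d'=\max_{x\in\C}\,\min_{y\in S}\,(\Xi(x,y)-\zeta(x)).$$
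The maxima exist because $\Xi$ is continuous and $\zeta$ is radially increasing near infinity. The \emph{critical depth} $d$ vanishes if and only if all sublevel sets of $\zeta$ are connected. In particular $d>0$ if $S=\{\zeta=0\}$ is disconnected. The number $d'\le d$ measures the deepest well of $\zeta$ that does not meet the droplet.

\subsection{The relaxation rate}
Our first result makes no assumption on the topology or the regularity of $S$.

\begin{thm}[``Arrhenius law'']\label{main}
Let $\beta>0$ and let $Q$ satisfy \eqref{growth}. There is a constant $C$ such that, for all large $n$,
$$\exp\Big(-\frac\beta2\,nd-Cn^{2/3}\log^3n\Big)\le\lambda_n\le n^C\exp\Big(-\frac\beta2\,nd\Big).$$
If $\beta\le2$, then moreover $\lambda_n\ge n^{-C}\exp(-\frac\beta2nd)$.
\end{thm}

Hence the gas relaxes in subexponential time precisely when $d=0$, and in that case the time is polynomial for $\beta\le2$.

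\begin{ex}
For $Q=|z|^2$ we have $d=0$. For the lemniscate potential $Q=|z|^4-2t\re z^2$ with $t>0$, the droplet is $\{|z^2-t|^2\le\frac12\}$, and outside of it
$$\zeta=|z^2-t|^2-\tfrac12-\tfrac12\log(2|z^2-t|^2).$$
So $d=0$ for $t^2\le\frac12$. For $t^2>\frac12$ the droplet splits in two, and $d=t^2-\frac12-\frac12\log(2t^2)$.
\end{ex}

\subsection{Tunnelling rates}
For sharper results we consider droplets with two components. We say that $Q$ satisfies condition (P) if the following holds.

\begin{itemize}
\item[(P1)] $S=\{\zeta=0\}=S_0\cup S_1$, where $S_0$ and $S_1$ are connected. The set $S_0$ lies inside and $S_1$ lies outside a smooth Jordan curve $\Gamma$, near which $Q$ is smooth, and $\min_\Gamma\zeta=d$.
\item[(P2)] Let $\Pi=\{p\in\Gamma:\zeta(p)=d\}$ be the \emph{pass}, and let $\nn$ be the outer unit normal of $\Gamma$. On a closed neighbourhood $\Gamma'$ of $\Pi$ in $\Gamma$ we have $\partial_\nn\zeta=0$ and $\kappa:=-\partial_\nn^2\zeta>0$. For $p\in\Pi$ and small $t>0$, the points $p-t\nn$ and $p+t\nn$ belong to the components of $\{\zeta<d\}$ which contain $S_0$ and $S_1$, respectively.
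\item[(P3)] $d'<d$.
\end{itemize}

The pass may consist of nondegenerate saddle points, with $\Gamma$ following the curves of steepest ascent, as in the example with $t^2>\frac12$. It may also be a circular ridge, as for a radial potential.

Let $N$ be the number of particles inside $\Gamma$. Let $R_n(p;k)$ be the density, with respect to $dA$, for finding a particle at $p$ and exactly $k$ of the other particles inside $\Gamma$. Put
\begin{equation}\label{flux}
\pi_n(k)=\Prob(N=k),\qquad J_n(k)=\frac1{\pi n}\int_{\Gamma'}R_n(p;k)\sqrt{\frac{\beta n\kappa(p)}{4\pi}}\,|dp|.
\end{equation}
We let $\mathcal N_n(t)$ be the stationary birth-death chain on $I_n=\{k\in\Z:|k-n\sigma(S_0)|\le\log^2n\}$ with jump rates
$$k\to k+1:\ \ J_n(k)/\pi_n(k),\qquad\qquad k+1\to k:\ \ J_n(k)/\pi_n(k+1).$$
Its eigenvalues are denoted $0=\Lambda_{n,0}<\Lambda_{n,1}\le\cdots$.

\begin{thm}[``Eyring--Kramers law'']\label{sharp}
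Let $\beta>0$ and assume \eqref{growth} and \emph{(P)}. Then, as $n\to\infty$,
$$\lambda_n=(1+o(1))\,\Lambda_{n,1}=\exp\Big(-\frac\beta2\,nd+O(\log^5n)\Big).$$
Moreover, the following holds for every fixed $a>0$.
\begin{itemize}
\item[(i)] $\lambda_{n,j}=(1+o(1))\Lambda_{n,j}$ whenever one of these two numbers is at most $n^ae^{-\beta nd/2}$.
\item[(ii)] Let $N(t)$ be the number of particles inside $\Gamma$ for the stationary dynamics, and suppose that $T_n\ge n^{-a}e^{\beta nd/2}$; for instance $T_n=1/\lambda_n$. For fixed times $t_1<\cdots<t_l$, uniformly over functions $g_i$ with $|g_i|\le1$,
$$\mathbb E\prod_ig_i(N(t_iT_n))-\mathbb E\prod_ig_i(\mathcal N_n(t_iT_n))\to0.$$
\end{itemize}
\end{thm}

\subsection{Rates with oscillatory behaviour}
The quantities in \eqref{flux} refer only to the equilibrium state, and in the setting of \cite{ACC} they can be computed. Let $\beta=2$, and let $Q(z)=q(|z|)$ be smooth and satisfy \eqref{growth} and (P) with $\Gamma=\{|z|=r_*\}$. Let $G=\{r_1<|z|<r_2\}$ be the gap containing $\Gamma$, and assume that $\Delta Q>0$ on $\partial G$. The potential $0.1|z|^6-0.8|z|^4+1.8|z|^2$ pictured in \cite{ACC} is an example. In $G$ we have $\check Q=A+B\log|z|$ with $B=2\sigma(S_0)$, see \cite[Proposition 1.2]{ACC}.

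For $x\in\R$, consider the birth-death chain on $\Z$ with rates
\begin{equation}\label{chain}
k\to k+1:\ \ \frac{\sqrt{\Delta Q(r_2)}}{r_2}\Big(\frac{r_*}{r_2}\Big)^{2(k-x)},\qquad
k+1\to k:\ \ \frac{\sqrt{\Delta Q(r_1)}}{r_1}\Big(\frac{r_*}{r_1}\Big)^{2(k-x)}.
\end{equation}
It has discrete spectrum $0=\Lambda_0<\Lambda_1(x)\le\cdots$, and each $\Lambda_j$ has period $1$ in $x$. Its invariant law is proportional to $(r_1/r_2)^{(k-\alpha)^2}$, where
$$\alpha=x+\frac{\log(\Delta Q(r_2)/\Delta Q(r_1))}{4\log(r_2/r_1)}.$$
This is the discrete Gaussian of \cite{ACC}. Put $\varrho=(r_1/r_2)^2$, $v=(r_*/r_2)^2$ and $(t)_\infty=\prod_{i\ge0}(1-t\varrho^i)$.

\begin{thm}[``Radial case'']\label{radial}
Let $x_n$ be the fractional part of $Bn/2$, and set
$$\eps_n=\frac2\pi\,r_*\sqrt{|\Delta Q(r_*)|}\;\frac{(\varrho)_\infty^2}{(v)_\infty(\varrho/v)_\infty}\;e^{-nd}.$$
Then $\lambda_{n,j}=(1+o(1))\,\eps_n\Lambda_j(x_n)$ for each fixed $j\ge1$. Along any subsequence on which $x_n\to x$, the finite-dimensional distributions of $N(t/\eps_n)-\lfloor Bn/2\rfloor$ converge to those of the stationary chain \eqref{chain}.
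\end{thm}

\subsubsection{Main strategy}
Two things must be excluded: traps far from equilibrium, and barriers between configurations which look alike on the macroscopic scale.

The first is done by a minimum principle. In \emph{any} configuration, some particle sits where the potential of the excess charge is largest. For that particle, the excess charge can only help it move, so it faces no barrier other than $n\zeta$. The discrete form of this principle is Lemma \ref{interp}. It lets us move every configuration downhill until its excess potential is $O(\log n)$.

For the second, we take two such configurations and exchange their particles across a moving strip of width $n^{-1/3}$. A sharp cut could create a line charge with energy of order $n$, which is too much. We cut fractionally instead, and then round to genuine configurations, using that the Coulomb energy is convex.

\subsection{Comparison with related work}
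Bolley, Chafa\"i and Fontbona \cite{BCF} proved a Poincar\'e inequality for the planar gas with quadratic potential and each fixed $n$; see also \cite{LM}. Chafa\"i \cite{Ch} recently found the optimal inequality for the complex Ginibre ensemble. For that ensemble his result is much sharper than Theorem \ref{main}. Inequalities that are uniform in $n$ have been obtained at mean-field temperatures, where $\beta\to0$ with $n$ \cite{BM,Ro}. We know of no earlier subexponential bound for a fixed $\beta>2$, and of no earlier determination of the relaxation rate for a disconnected planar droplet. Equilibrium fluctuations through a gap are treated in \cite{ACC,AC}.

For one particle at low temperature, the role of the critical depth is classical \cite{HKS}, as is the Eyring--Kramers formula \cite{BEGK}. The reduction of a metastable process to a Markov chain is developed in \cite{BL}. Those results concern a fixed landscape, or take fast mixing within the wells as a hypothesis. The picture of single eigenvalues tunnelling through the effective potential comes from the physics of Hermitian matrix models \cite{Da,BDE}.

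Several tools are borrowed. Encoding a path by a complementary configuration is due to Jerrum and Sinclair \cite{JS}, and sweeping an interface is standard for short-range spin systems \cite{Ma}. The rounding step is the pipage rounding of \cite{AS}. Lagrange interpolation was applied to Coulomb gases at general $\beta$ by Ameur \cite{Am}, and Lemma \ref{basic}(c) is of the type proved there. Lemma \ref{downup} is a continuous version of results in \cite{ALOV,KO,Op}.

\subsection{Further comments}
We do not claim that the exponent $2/3$ is optimal. On heuristic grounds, a first order phase transition would force the exponent to be at least $1/2$ at the transition temperature. Theorem \ref{sharp} holds for every $\beta$, but outside the setting of Theorem \ref{radial} we evaluate the equilibrium quantities \eqref{flux} only up to factors $\exp(O(\log^5n))$.

\subsection{Plan of this paper}
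Section \ref{prep} contains the interpolation inequality and the one-particle estimates. Section \ref{descent} deals with configurations far from equilibrium, and Section \ref{sweep} with the exchange argument. Theorems \ref{main}, \ref{sharp} and \ref{radial} are proved in Sections \ref{pfmain}, \ref{pfsharp} and \ref{pfradial}.

\section{Preparations}\label{prep}

We write $b=\beta/2$ and $\log_-t=\log\min(t,1)$. The letters $C,c$ denote positive constants depending only on $Q$, $\beta$ and $\Gamma$, and $n$ is always large. Configurations are regarded as sets. By mollification, it suffices to prove our inequalities for symmetric $F\in C^1$ with $F$ and $\nabla F$ bounded.

The function $V$ is Lipschitz and bounded below, with $V=\log|z|^2+O(1/|z|)$ and $\nabla V=O(1/|z|)$ at infinity. By \eqref{growth} we can fix $R$ such that, for $|z|\ge R-2$, we have $\zeta(z)\ge1$ and
\begin{equation}\label{inward}
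\langle\nabla\zeta(z),e\rangle\le-c\quad\text{for all unit vectors $e$ with }|e+z/|z||\le c_0.
\end{equation}
We note that
\begin{equation}\label{onepoint}
\log|z-x|^2-V(z)=2\log_-|z-x|+O(1),\qquad z\in\C,\ |x|\le R.
\end{equation}

\subsection{One particle in the field of the others}
For a set $Z$ of at most $n$ points, put
$$U_Z(z)=\sum_{w\in Z}\log|z-w|^2-|Z|\,V(z),\qquad\Phi_Z=n\zeta+(n-|Z|)V-U_Z.$$
Then $U_Z(\infty)=0$. Up to a constant, $\Phi_Z(z)$ is the increase of the Hamiltonian when $z$ is added to $Z$. Write $F_Z(z)=F(Z\cup\{z\})$. There is a measure $\mu$ on sets of $n-1$ points, with density proportional to $e^{-bH_n(Z)}$, such that
$$\E F=\iint F_Z\,e^{-b\Phi_Z}\,dA\,d\mu(Z),\qquad\cE(F)=\int D_Z\,d\mu(Z),\qquad D_Z:=\int|\nabla F_Z|^2e^{-b\Phi_Z}\,dA.$$
A \emph{shift} is a point $w$ with $|w|\le1/n$. Proportions of shifts refer to area.

\begin{lem}\label{basic}
\emph{(a)} $U_Z$ attains its maximum at some $y\in S$, and $U_Z(y+w)\ge\max U_Z-C$ for at least three quarters of the shifts $w$.

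\emph{(b)} If $x\in Z$, then $\max U_{Z\setminus x}\le\max U_Z+C\log n$.

\emph{(c)} The conditional density $\rho_Z$ of one particle, given the set $Z$ of the other $n-1$ particles, satisfies $\rho_Z\le Cn^2e^{-bn\zeta}$.
\end{lem}

\begin{proof}
The function $U_Z$ is subharmonic off $S$, also at infinity, so its maximum is attained on $S$. Since $U_Z+|Z|V$ is subharmonic and $V$ is Lipschitz, the average of $U_Z(y+w)$ over all shifts is at least $U_Z(y)-C$, for every $y$. Markov's inequality gives (a).

For (b), apply the same mean value inequality to $U_{Z\setminus x}=U_Z-\log|\cdot-x|^2+V$ at a maximum point in $S$.

By (a) and the local Lipschitz continuity of $\zeta$, we have $\int e^{-b\Phi_Z}dA\ge cn^{-2}e^{b\max U_Z}$. This gives (c).
\end{proof}

In particular, the one-point function of the gas is at most $Cn^3e^{-bn\zeta}$.

\subsection{A minimum principle}
For a configuration $X$ of $n$ points, put
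$$u_x=U_{X\setminus x}(x)\quad(x\in X),\qquad u^-=\min_{x\in X}u_x,\qquad u^+=\max U_X.$$
By Lemma \ref{basic}(b), $u_x\le u^++C\log n$.

\begin{lem}\label{interp}
Let $\psi$ be bounded, $n$-Lipschitz and harmonic outside a fixed disc, and suppose that $\varphi=(n-1)V+\psi$ is subharmonic. Then, for $x\in X$ and $z\notin X\setminus x$,
$$U_{X\setminus x}(z)-\psi(z)\ge\min_{w\in X}\,(u_w-\psi(w))-C\log n-2\log\Big(1+\sum_{w\in X\setminus x}\frac{|z-x|}{|z-w|}\Big).$$
\end{lem}

\begin{proof}
We use the following case of the Ohsawa--Takegoshi theorem \cite{Oh}. If $\varphi$ is subharmonic on $\C$ and finite at $0$, there is an entire function $f$ with $|f(0)|^2=e^{\varphi(0)}$ and
$$\int|f(w)|^2e^{-\varphi(w)}(1+|w|^2)^{-2}\,dA(w)\le C,$$
where $C$ is an absolute constant. Our weight satisfies $\varphi\le(n-1)\log(1+|w|^2)+O(1)$, so $f$ is a polynomial of degree less than $n$. Rotations of the Riemann sphere act on such weights and polynomials, and they preserve the measure $(1+|w|^2)^{-2}dA$. We may therefore replace the normalization at $0$ by $|f(z)|^2=e^{\varphi(z)}$, with the same $C$.

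The sub-mean value inequality on discs of radius $1/n$ gives $|f|^2\le Cn^2e^\varphi$ on a large fixed disc. By the maximum principle this bound holds on all of $\C$.

Let $P$ be the monic polynomial with zero set $X$. Lagrange's formula says that
$$\frac{f(z)(z-x)}{P(z)}=\frac{f(x)}{P'(x)}+\sum_{w\in X\setminus x}\frac{f(w)}{P'(w)}\,\frac{z-x}{z-w}.$$
The squared modulus of the left side is $\exp(\psi(z)-U_{X\setminus x}(z))$, while $|f(w)/P'(w)|^2\le Cn^2\exp(\psi(w)-u_w)$ for all $w\in X$. The lemma follows.
\end{proof}

\subsection{Regular configurations}

\begin{defn}
Let $\log n\le M\le n^{9/10}$. A set $Z$ with $n-2\le|Z|\le n$ is \emph{$M$-regular} if $n\zeta\le M$ on $Z$, its points are at mutual distance at least $e^{-M}$, and
$$2\log_-\dist(z,Z)-M\le U_Z(z)\le M,\qquad z\in\C.$$
We let $\mathcal G_M$ be the set of $n$-point configurations $X$ such that $u^+-u^-\le M$ and $n\zeta\le3M$ on $X$.
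\end{defn}

Regular configurations lie in the disc $|z|<R-2$.

\begin{lem}\label{reg}
\emph{(a)} Let $Z$ be $M$-regular. Removing a point gives an $(M+C\log n)$-regular set. Adding a point $y$ with $n\zeta(y)\le M'$ and $\dist(y,Z)\ge e^{-M'}$, where $M'\ge\log n$, gives an $(M+CM')$-regular set.

\emph{(b)} Every $X\in\mathcal G_M$ is $CM$-regular.
\end{lem}

\begin{proof}
Part (a) follows from \eqref{onepoint} and Lemma \ref{basic}(b). When adding $y$, one also uses that $\max(\dist(z,Z),|z-y|)\ge\dist(y,Z)/2$.

For (b), apply Lemma \ref{interp} with $\psi=0$ and with $x$ a point of $X$ nearest to $z$. This gives $U_{X\setminus x}(z)\ge u^--C\log n$. Letting $z\to\infty$, we get $u^-\le C\log n$. Also $u^+\ge U_X(\infty)=0$. Hence $u^\pm=O(M)$, and \eqref{onepoint} gives the required bounds on $U_X$. Finally, for distinct $x,w\in X$, two applications of Lemma \ref{basic}(b) give $u^-\le u_x\le u^++C\log n+\log|x-w|^2$. This proves the separation.
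\end{proof}

\subsection{Moving one particle}
A \emph{route} from $x$ to $y$ is a polygonal path $\gamma$ of length at most $Cn$, staying within distance $C$ of $x$, which starts at a point $x_1$ with $|x_1-x|\le1$ and ends at $y$. For a shift $w$, let $\gamma_w$ be the segment $[x,x_1+w]$ followed by $\gamma+w$.

If $x$ and $y$ belong to a connected subset $E$ of a fixed disc, there is a route from $x_1=x$ to $y$ such that every $\gamma_w$ stays within distance $C/n$ of $E$. Indeed, it suffices to join the centres of a chain of distinct grid squares of side $1/n$ which meet $E$.

Given a set $Z\not\ni x$ of at most $n$ points, we call $w$ \emph{free} if $|z-p|\ge n^{-5}|z-x|$ for all $z\in\gamma_w$ and all $p\in Z$.

\begin{lem}\label{route}
At least three quarters of the shifts are free. If $\mathscr W$ consists of at least half of the shifts, and $T$ contains $\gamma_w$ for all $w\in\mathscr W$, then for $f\in C^1$
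$$\frac1{|\mathscr W|}\int_{\mathscr W}(f(x)-f(y+w))^2\,dA(w)\le n^C\int_T\frac{|\nabla f(z)|^2}{|z-x|}\,dA(z).$$
\end{lem}

\begin{proof}
The direction of the first segment has density at most $Cn$, and each $p$ excludes an angle $O(n^{-5})$. On the remaining part of the path, each $p$ excludes a set of shifts of area $O(n\cdot n^{-5})$. Summing over $p$, the excluded proportion is $O(1/n)$.

For the inequality, apply the Cauchy--Schwarz inequality along $\gamma_w$ and average over $w$, using polar coordinates centred at $x$ on the first segment.
\end{proof}

\begin{lem}\label{jump}
Let $Z$ be an $M$-regular set of $n-1$ points and let $t\le d+1$. Let $\mathscr A$ be the set of pairs $(x,y)$ such that $\Xi(x,y)\le t$ and $\dist(\{x,y\},Z)\ge e^{-M}$. Then
$$\iint_{\mathscr A}(F_Z(x)-F_Z(y))^2\,dA(x)\,dA(y)\le e^{bnt+CM}D_Z.$$
\end{lem}

\begin{proof}
Take a route from $x$ to $y$ along $\{\zeta\le t\}$, and the trivial route from $y$ to $y$. At least half of the shifts are free for both. The corresponding paths stay at distance at least $n^{-5}e^{-M}/2$ from $Z$, so $\Phi_Z\le nt+CM$ on them. By Lemma \ref{route},
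$$(F_Z(x)-F_Z(y))^2\le e^{bnt+CM}\int|\nabla F_Z|^2e^{-b\Phi_Z}\Big(\frac1{|z-x|}+\frac1{|z-y|}\Big)dA(z).$$
Now integrate over the bounded set $\mathscr A$.
\end{proof}

We record two simple bounds. If $\zeta(x),\zeta(y)\le\delta$, then $\Xi(x,y)\le d+\delta$. If (P) holds and, in addition, $x$ and $y$ are on the same side of $\Gamma$, then $\Xi(x,y)\to0$ uniformly as $\delta\to0$. The latter holds because $x$ and $y$ are close to the same connected set $S_i$.

\section{Descent to equilibrium}\label{descent}

\begin{prop}\label{hardy}
For $\log n\le M\le\log^7n$,
$$\E[F^2\1_{\mathcal G_M^c}]\le n^Ce^{-cM}\,\E F^2+n^Ce^{bnd+2bM}\,\cE(F).$$
Under \emph{(P)}, the factor $e^{bnd+2bM}$ can be replaced by $e^{bnd-cM}$.
\end{prop}

\begin{proof}
We may assume that $M$ exceeds a large multiple of $\log n$, since otherwise there is nothing to prove. Put $\tau=M/10$. We claim that for each $X\notin\mathcal G_M$ there are a point $x\in X$, a route from $x$ to some $y$, and a set $\mathscr W$ of at least half of the shifts, with the following property. For $Z=X\setminus x$ and $w\in\mathscr W$,
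\begin{equation}\label{move}
\max_{\gamma_w}\Phi_Z\le\Phi_Z(x)+L+C\log n,\qquad\Phi_Z(y+w)\le\Phi_Z(x)-\tau+C\log n.
\end{equation}
Here $L=nd+2M$ in general, and $L=nd-cM$ under (P).

Assume the claim. By Lemma \ref{route}, for $X\notin\mathcal G_M$,
$$F(X)^2\le n^C\sum_{x\in X}\Big(\int_{T_1}F_Z^2\,dA+\int_{T_2}\frac{|\nabla F_Z(z)|^2}{|z-x|}\,dA(z)\Big).$$
The sets $T_1$ and $T_2$ consist of those $z$ with $|z-x|\le C$ for which $\Phi_Z(z)-\Phi_Z(x)-C\log n$ is at most $-\tau$ and at most $L$, respectively. Multiply by $e^{-b\Phi_Z(x)}$ and integrate, first in $x$ and then in $z$ and $Z$. This gives the proposition.

It remains to prove the claim. If $u_x\le u^-+\theta$, then Lemma \ref{interp} with $\psi=0$ shows that, for free $w$,
\begin{equation}\label{along}
\Phi_Z(z)-\Phi_Z(x)\le n(\zeta(z)-\zeta(x))+\theta+C\log n,\qquad z\in\gamma_w.
\end{equation}

\emph{Case 1: for some $\theta\le2M$ there is $x\in X$ with $u_x\le u^-+\theta$ and $n\zeta(x)\ge\theta+\tau$.}

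If $|x|>R$, take $x_1=y=x-x/|x|$. By \eqref{inward}, $\zeta$ decreases along $\gamma_w$, in total by at least $c$. If $|x|\le R$, take a route to a point $y\in S$ along $\{\zeta\le\zeta(x)+d'\}$. In both situations \eqref{along} gives \eqref{move} for all free $w$, with $L=nd'+2M$. This suffices, because $d'\le d$, with strict inequality under (P).

\emph{Case 2: Case 1 does not occur.}

If we had $u^+-u^-\le M$, then all $x$ would satisfy $u_x\le u^-+2M$, and one of them would have $n\zeta(x)>3M$. That is Case 1. Hence $u^+-u^->M$. Also, all points of
$$X^-=\{x\in X:u_x\le u^-+\tau\}$$
satisfy $n\zeta(x)<2\tau$.

Let $y\in S$ be a maximum point of $U_X$. Given $x\in X^-$ and a route from $x$ to $y$, let $\mathscr W$ be the set of free shifts with $U_X(y+w)\ge u^+-C$. Since $U_Z\ge U_X-C$ by \eqref{onepoint}, we have
$$\Phi_Z(y+w)\le-u^++C\le\Phi_Z(x)+\tau-M+C,\qquad w\in\mathscr W.$$
This is the second inequality in \eqref{move}. Choosing the route along $\{\zeta\le\zeta(x)+d\}$, we get the first one from \eqref{along}, with $L=nd+\tau$. This completes the general case.

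Now assume (P), and say that $y\in S_1$; the other case is symmetric. If some $x\in X^-$ lies outside $\Gamma$, then $\Xi(x,y)=o(1)$, and we can take $L=o(n)$.

Otherwise, all of $X^-$ lies close to $S_0$. Let $\Gamma_0$ be a smooth Jordan curve slightly inside $\Gamma$, and let $\Omega$ be the side of $\Gamma_0$ on the Riemann sphere which contains $S_1$. Let $\psi_0$ be the Green potential of $\sigma|_{S_1}$ in $\Omega$, extended by zero and normalized to have maximum $1$. It is Lipschitz, it is positive on $\Gamma$, it vanishes near $S_0$, and $\Delta\psi_0\,dA\ge-C\,d\sigma$. So Lemma \ref{interp} applies to $\psi=\tau\psi_0$.

Since $\psi=0$ on $X^-$ and $\psi\le\tau$ everywhere, $\min_w(u_w-\psi(w))=u^-$. Choose $x$ with $u_x=u^-$. For free $w$, we obtain the following improvement of \eqref{along}:
$$\Phi_Z(z)-\Phi_Z(x)\le n\zeta(z)-\tau\psi_0(z)+C\log n,\qquad z\in\gamma_w.$$
By (P2), there is a fixed path from $S_0$ to $S_1$ on which $\zeta<d$, except at one point $p\in\Pi$. Take a route which goes from $x$ to the nearest point of $S_0$, and then follows $S_0$, this path, and $S_1$. Near $p$ we have $\psi_0\ge c$ and $\zeta\le d+C/n$ on $\gamma_w$. Elsewhere on $\gamma_w$ we have $\zeta\le d-c$. Thus \eqref{move} holds with $L=nd-c\tau$.
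\end{proof}

Taking $F=1$, we get
\begin{equation}\label{tail}
\Prob(\mathcal G_M^c)\le n^Ce^{-cM}.
\end{equation}

\section{Exchanging two configurations}\label{sweep}

In this section $\log n\le M\le\log^7n$, and we put
$$\ell=n^{-1/3},\qquad K=n^{2/3}M^3.$$
Let $\mathcal C_M$ be the set of pairs $(X,Y)$ of $M$-regular $n$-point configurations with $\dist(X,Y)\ge e^{-M}$.

We treat two situations at once. In the first, all points of $X\cup Y$ form a single \emph{class}. In the second, (P) holds, $N(X)=N(Y)$, and the points on the two sides of $\Gamma$ form two classes.

\begin{lem}\label{exchange}
Let $(X,Y)\in\mathcal C_M$. There is a sequence of at most $n^2$ partitions $(X_t,Y_t)$ of $X\cup Y$, leading from $(X,Y)$ to $(Y,X)$, such that each step exchanges two points of the same class, and
\begin{itemize}
\item[(a)] $H_n(X_t)+H_n(Y_t)\le H_n(X)+H_n(Y)+CK$;
\item[(b)] $X_t$ is $CK$-regular;
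\item[(c)] for some $s\in\ell\Z$ with $|s|\le R+1$, the set $X_t$ differs from $(Y\cap\{\re z<s\})\cup(X\cap\{\re z\ge s\})$ in at most $Cn^{2/3}$ points.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: the energy as a norm.}
The kernel $\log((R+2)^2/|z-z'|^2)$ is positive definite on signed measures in the disc $D=\{|z|\le R+1\}$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the associated inner product and norm.

Put $W=X\cup Y$ and $r=n^{-5}e^{-M}$. Let $e_w$ be the uniform probability measure on the disc of radius $r$ about $w$, and identify $p\in\R^W$ with $\sum p_we_w$. All products $\langle e_w,e_{w'}\rangle$ are $O(M)$.

Call $p$ \emph{neutral} if its sum over each class is zero. A neutral sign vector $\eps\in\{\pm1\}^W$ defines a partition $X_\eps=\{\eps=1\}$, $Y_\eps=\{\eps=-1\}$. By the mean value property of the logarithm,
\begin{equation}\label{norm}
H_n(X_\eps)+H_n(Y_\eps)=\tfrac14\|\eps\|^2+\text{(a constant depending only on $W$)}.
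\end{equation}

Let $\nu$ be the sign vector of $(X,Y)$, viewed as a measure, and let $h(z)=\int\log|z-z'|^2d\nu(z')$. Then $d\nu=\Delta h\,dA$. The function $h$ is the average of $U_X-U_Y$ over discs of radius $r$, and by regularity the averages of $U_X$ and $U_Y$ are $O(M)$ everywhere. Hence
$$|h|\le CM,\qquad\|\nu\|^2=\tfrac14\int|\nabla h|^2\,dA=-\int h\,d\nu\le CnM.$$
Testing the Laplacians of the averages of $U_X$ and $U_Y$ against a cutoff function, we also see that a vertical strip of width $O(\ell)$ contains at most $C(n\ell+M/\ell)\le Cn^{2/3}$ points of $W$.

\emph{Step 2: a fractional cut.}
Fix $s$. Choose a smooth function $m$ with $|m|\le1$ and $m=1$ off $D$, such that in the disc $|z|\le R$ we have $m=-1$ for $\re z\le s$ and $m=1$ for $\re z\ge s+\ell$. We arrange that the derivatives of order $k=1,2$ are $O(\ell^{-k})$ in the strip $s\le\re z\le s+\ell$ and $O(1)$ elsewhere.

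By Green's formula, with $g_z=\log|z-\cdot|^2$,
$$\int g_z\,m\,d\nu=m(z)h(z)+\int h\,\big(g_z\Delta m+\tfrac12\nabla g_z\cdot\nabla m\big)\,dA=O(M/\ell),\qquad z\in D.$$
In the same way, the mass which $m\nu$ gives to each class is $O(M/\ell)$. (For two classes, multiply $m$ by a fixed cutoff function separating $S_0$ from $S_1$.) So the potential of $m\nu$ for our kernel is $O(M/\ell)$ on $D$.

Now write $m\nu=\nu_1+\nu_2$, where
$$d\nu_1=\tfrac14\operatorname{div}(m\nabla h-h\nabla m)\,dA,\qquad d\nu_2=h\,\Delta m\,dA.$$
The measure $\nu_1$ has total mass zero. The gradient of its potential is the orthogonal projection of $m\nabla h-h\nabla m$ onto gradients. Therefore
$$\|\nu_1\|\le\tfrac12\|m\nabla h-h\nabla m\|_{L^2(dA)}\le\|\nu\|+CM\ell^{-1/2}.$$
The total variation of $\nu_2$ is $O(M/\ell)$, so $\langle m\nu,\nu_2\rangle=O(M^2/\ell^2)$. Consequently,
$$\|m\nu\|^2=\|\nu_1\|^2+2\langle m\nu,\nu_2\rangle-\|\nu_2\|^2\le\|\nu\|^2+C\sqrt{nM}\,M\ell^{-1/2}+CM^2\ell^{-2}\le\|\nu\|^2+CK.$$

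Define $p^s\in[-1,1]^W$ by $p^s_w=m(w)\nu_w$. The function $m$ oscillates by $O(r/\ell)$ on each small disc, so all of the above estimates hold with $p^s$ in place of $m\nu$.

\emph{Step 3: rounding.}
If the sum of $p^s$ over a class is $\eta>0$, we make it zero by lowering at most $\eta+1$ of the positive coordinates, staying in $[-1,1]$. We proceed similarly if $\eta<0$. Since $\eta=O(M/\ell)$ and $\langle p^s,e_w\rangle=O(M/\ell)$, the squared norm increases by at most $CM^3/\ell^2=CK$.

We now have a neutral vector $p$ with at most $Cn^{2/3}$ coordinates in the open interval $(-1,1)$. A class cannot contain exactly one such coordinate, since it has an even number of points and its sum is zero. If a class contains two of them, $w$ and $w'$, we move $p$ in the direction $\pm(e_w-e_{w'})$ until one of the two coordinates reaches $\pm1$. We choose the sign so that the direction has nonpositive inner product with $p$. Then $\|p\|^2$ increases by at most $CM$.

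Repeating this, we obtain a neutral sign vector $\eps^s$ with $\|\eps^s\|^2\le\|\nu\|^2+CK$, which differs from $p^s$ in at most $Cn^{2/3}$ coordinates. For $s\le-R$ we have $\eps^s=\nu$, and for $s\ge R$ we have $\eps^s=-\nu$.

\emph{Step 4: joining consecutive cuts.}
By neutrality, $\eps^{s+\ell}-\eps^s$ is a sum of at most $Cn^{2/3}$ exchanges $\delta_i=2(e_w-e_{w'})$, with disjoint supports and with $w,w'$ in the same class. Suppose that some of them have been performed, leading to $\eps$. Summing over the remaining ones,
$$\sum_i2\langle\eps,\delta_i\rangle=2\langle\eps,\eps^{s+\ell}-\eps\rangle\le\|\eps^{s+\ell}\|^2-\|\eps\|^2.$$
So one of them satisfies $\|\eps+\delta_i\|^2\le\max(\|\eps\|^2,\|\eps^{s+\ell}\|^2)+CM$, and we perform it next. All intermediate vectors then have squared norm at most $\|\nu\|^2+CK$. Letting $s$ run through $\ell\Z\cap[-R-1,R+1]$, we obtain a sequence of $O(n)$ exchanges. It satisfies (c), and by \eqref{norm} it satisfies (a).

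Finally, each $\eps$ in the sequence differs from some $p^s$ in at most $Cn^{2/3}$ coordinates. Hence its logarithmic potential is $O(K)$ on $D$, and by the maximum principle on all of $\C$. Since
$$2U_{X_\eps}=U_X+U_Y+\sum_w\eps_w\log|\cdot-w|^2,$$
the averages of $U_{X_\eps}$ over discs of radius $r$ are $O(K)$. Averaging changes $U_{X_\eps}$ by $O(1)$, except within distance $r$ of a point of $X_\eps$, where it removes the logarithmic singularity. This proves (b).
\end{proof}

\begin{prop}\label{flow}
We have
$$\iint_{\mathcal C_M}(F(X)-F(Y))^2\,d\Prob(X)\,d\Prob(Y)\le e^{bnd+CK}\,\cE(F).$$
Under \emph{(P)}, the integral over those pairs in $\mathcal C_M$ for which $N(X)=N(Y)$ is at most $e^{o(n)}\cE(F)$.
\end{prop}

\begin{proof}
Write $F(X)-F(Y)$ as a telescoping sum along the sequence in Lemma \ref{exchange}, and apply the Cauchy--Schwarz inequality. The measure $\Prob\otimes\Prob$ is obtained by integrating over $W=X\cup Y$ with respect to Lebesgue measure, and summing over the partitions of $W$ with weight proportional to $e^{-b(H_n(X)+H_n(Y))}$.

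Fix $W$. By (c), a given partition $(X',Y')$ occurs in the sequences of at most $e^{CK}$ initial partitions. By (a), each of these has weight at most $e^{CK}$ times that of $(X',Y')$. So our integral is at most
$$e^{CK}\iint\sum_{x\in X'}\sum_{y\in Y'}\big(F(X')-F((X'\setminus x)\cup y)\big)^2\,d\Prob(X')\,d\Prob(Y').$$
Here we keep only the terms for which $x$ and $y$ are in the same class and both configurations inside $F$ are $CK$-regular.

Integrate out $Y'$, using that the one-point function is at most $Cn^3$. The set $Z=X'\setminus x$ is $CK$-regular, so $e^{-b\Phi_Z(x)}\le e^{CK}$. Now apply Lemma \ref{jump} and integrate with respect to $\mu$. We can take $t=d+CK/n$ in the case of one class, and $t=o(1)$ in the case of two classes.
\end{proof}

\section{Proof of the Arrhenius law}\label{pfmain}

Fix $M=C_0\log n$, with $C_0$ so large that $n^Ce^{-cM}\le n^{-2}$ in Proposition \ref{hardy}. Then
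\begin{equation}\label{h2}
\E[F^2\1_{\mathcal G_M^c}]\le n^{-2}\,\E F^2+n^Ce^{bnd}\cE(F).
\end{equation}

\subsection{The lower bound for all $\beta$}
Let $M'$ be a large multiple of $\log n$. If $X\in\mathcal G_M$, then the probability that $(X,Y)\notin\mathcal C_{M'}$ is at most $\Prob(\mathcal G_M^c)+Cn^4e^{-2M'}\le1/10$. For $\E F=0$ we obtain, by symmetry in $X$ and $Y$,
$$2\,\E F^2\le\iint_{\mathcal C_{M'}}(F(X)-F(Y))^2\,d\Prob\,d\Prob+4\,\E[F^2\1_{\mathcal G_M^c}]+\tfrac4{10}\,\E F^2.$$
Proposition \ref{flow} and \eqref{h2} now give $\E F^2\le\exp(bnd+Cn^{2/3}\log^3n)\,\cE(F)$.

\subsection{The lower bound for $\beta\le2$}
In this range, the exchange argument can be replaced by the following inequality.

\begin{lem}\label{downup}
If $\beta\le2$ and $F$ is symmetric, then $\Var F\le n\,\E\Var(F\mid z_1,\ldots,z_{n-1})$.
\end{lem}

\begin{proof}
Consider $k\ge2$ particles with density proportional to $\prod_{i<j}|z_i-z_j|^\beta\prod_j\omega(z_j)$, where $\omega$ is positive a.e.\ and has all moments. This class of laws is stable under conditioning on one particle. We claim that $\Cov(g(z_1),g(z_2))\le0$ for all bounded $g$.

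For $k=2$, consider the form $\iint|z-w|^\beta f(z)f(w)\,\omega(z)\omega(w)\,dA\,dA$. By Schoenberg's theorem \cite{Sc} it is nonpositive on the hyperplane $\int f\omega\,dA=0$, so it cannot be positive definite on a two-dimensional space. It is positive at $f=1$. Hence it is nonpositive on the functions that are orthogonal to $1$ with respect to the form, which is the claim.

For $k\ge3$, let $Tg(z)=\mathbb E[g(z_1)\mid z_2=z]$. This is a self-adjoint contraction on functions of mean zero. Conditioning on $z_3$ and using induction, we get $\langle g,Tg\rangle\le\|Tg\|^2$. So the spectrum of $T$ lies in $[-1,0]\cup\{1\}$. The point $1$ is not an eigenvalue, since $(z_1,z_2)$ has an a.e.\ positive density. Thus $T\le0$, and the claim follows.

Now let $F_k=\E[F\mid z_1,\ldots,z_k]$ and $v_k=\Var F_k$. Condition on $z_1,\ldots,z_{k-1}$, and write $F_k=g(z_k)$. Then $g(z_k)+g(z_{k+1})$ has covariance $2\Var g$ with $F_{k+1}$, and by the claim its variance is at most $2\Var g$. By the Cauchy--Schwarz inequality, the conditional variance of $F_{k+1}$ is at least $2\Var g$. Taking expectations gives $v_{k+1}-v_{k-1}\ge2(v_k-v_{k-1})$. So $v_k$ is convex in $k$, and $v_n-v_{n-1}\ge v_n/n$.
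\end{proof}

Let $X=Z\cup x$ have law $\Prob$, and let $X'=Z\cup y$ be obtained by resampling $x$ from $\rho_Z$. The pair $(X,X')$ is exchangeable, and the lemma says that $\Var F\le\frac n2\,\mathbb E(F(X)-F(X'))^2$.

Let $M'$ be a large multiple of $\log n$. If $X\in\mathcal G_M$, then by Lemmas \ref{basic}(c) and \ref{reg} both $X$ and $X'$ are $M'$-regular, except with conditional probability at most $n^{-2}$. The pairs that are both $M'$-regular contribute at most $n^Ce^{bnd}\cE(F)$, by Lemmas \ref{basic}(c) and \ref{jump}. Hence, for $\E F=0$,
$$\E F^2\le n^Ce^{bnd}\cE(F)+2n\,\E[F^2\1_{\mathcal G_M^c}]+2n^{-1}\E F^2.$$
By \eqref{h2}, $\lambda_n\ge n^{-C}e^{-bnd}$.

\subsection{The upper bound}
By \eqref{tail} and Lemma \ref{reg}, the set $Z$ of $n-1$ of the particles is $C\log n$-regular with probability at least $1/2$. In that event, $\rho_Z\ge n^{-C}e^{-bn\zeta}$ at all points of a fixed disc that are at distance at least $n^{-3}$ from $Z$.

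Suppose that $d>0$. Choose $x_0\in\C$ and $y_0\in S$ with $t:=\Xi(x_0,y_0)=\zeta(x_0)+d$. The component $\Omega$ of $\{\zeta<t\}$ containing $x_0$ does not contain $y_0$. Put
$$\chi=\1_\Omega\min(1,n(t-\zeta)),\qquad F=\sum_j\chi(z_j).$$
The gradient of $\chi$ is $O(n)$, and it is supported where $\zeta\ge t-1/n$. By Lemma \ref{basic}(c), $\cE(F)\le n^Ce^{-bnt}$. On the other hand, $\chi=1$ near $x_0$ and $\chi=0$ near $y_0$. Using the discs of radius $1/n$ about these points, we get
$$\Var F\ge\E\Var(F\mid Z)\ge n^{-C}e^{-bn\zeta(x_0)}.$$
Thus $\lambda_n\le n^Ce^{-bnd}$. If $d=0$, the same argument applies with $\chi$ a bump function of width $1/n$ centred at a point of $S$. The proof of Theorem \ref{main} is complete. \qed

\section{Tunnelling through the pass}\label{pfsharp}

We assume (P) throughout this section.

\subsection{Equilibrium estimates}
Let $\chi$ be a smooth function supported inside $\Gamma$ and equal to $1$ near $S_0$. If $Z$ is $M$-regular, then
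\begin{equation}\label{count}
N(Z)-|Z|\,\sigma(S_0)=\int U_Z\,\Delta\chi\,dA=O(M).
\end{equation}

\begin{lem}\label{lower}
For $k\in I_n$ we have $\pi_n(k)\ge e^{-C\log^5n}$ and $J_n(k)\ge e^{-bnd-C\log^5n}$.
\end{lem}

\begin{proof}
Let $\mathcal Z(k,M)$ be the set of $M$-regular configurations of $n-1$ points with $N=k$. For $C\log n$-regular $Z$ we have $\int e^{-b\Phi_Z}dA\le n^C$. So \eqref{tail} and \eqref{count} give $\mu(\mathcal Z(k_0,C\log n))\ge n^{-C}$ for some $k_0=n\sigma(S_0)+O(\log n)$.

Given $Z\in\mathcal Z(k,M)$, remove a point on one side of $\Gamma$. Then add a point within distance $1/n$ of the component of $S$ on the other side, at distance at least $n^{-3}$ from the remaining points. The available positions have area at least $cn^{-2}$, and the Hamiltonian increases by at most $CM$. By Lemma \ref{reg}(a),
$$\mu(\mathcal Z(k\pm1,M+C\log n))\ge e^{-CM}\mu(\mathcal Z(k,M)).$$
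After at most $2\log^2n$ steps we find that $\mu(\mathcal Z(k,C\log^3n))\ge e^{-C\log^5n}$ for all $k\in I_n$. Adding the last particle near $S_1$ gives the bound for $\pi_n(k)$. For $J_n(k)$, note that
\begin{equation}\label{flux2}
J_n(k)=\int_{N(Z)=k}j_Z\,d\mu(Z),\qquad j_Z:=\frac1\pi\int_{\Gamma'}e^{-b\Phi_Z(p)}\sqrt{\frac{bn\kappa(p)}{2\pi}}\,|dp|,
\end{equation}
and restrict the last integral to points within distance $1/n$ of $\Pi$.
\end{proof}

In particular, shrinking $\Gamma'$ changes $J_n(k)$ only by an exponentially small relative error.

Put $M=\log^6n$. Call a set of $n-1$ points \emph{typical} if it is $C_1M$-regular, and a set of $n$ points typical if it is $C_2M$-regular. By Lemma \ref{reg} we can choose $C_1$ and $C_2\ge1$ with the following two properties. Each $X\in\mathcal G_M$ is typical, and so are its subsets of $n-1$ points. If $Z$ is typical, $n\zeta(y)\le\log n$ and $\dist(y,Z)\ge n^{-3}$, then $Z\cup y$ is typical.

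By \eqref{tail} and Lemma \ref{basic}(c),
\begin{equation}\label{atyp}
\Prob(X\text{ atypical})\le e^{-cM},\qquad\int_{Z\text{ atypical}}e^{-b\Phi_Z(z)}\,d\mu(Z)\le e^{-bn\zeta(z)-cM}.
\end{equation}
In view of Lemma \ref{lower}, atypical configurations contribute a fraction at most $e^{-cM}$ to $\pi_n(k)$ and to $J_n(k)$, for every $k\in I_n$.

Let $\mathcal X_k$ be the set of typical $X$ with $N(X)=k$, and let $\mathcal X=\bigcup_{k\in I_n}\mathcal X_k$. By \eqref{count}, $\mathcal X$ contains $\mathcal G_{\log^{3/2}n}$. The second part of Proposition \ref{hardy} therefore gives
\begin{equation}\label{h3}
\E[F^2\1_{\mathcal X^c}]\le\eta_n\big(\E F^2+e^{bnd}\cE(F)\big).
\end{equation}
Here and below, $\eta_n$ denotes a quantity of the form $\exp(-c\log^{3/2}n)$.

\subsection{Comparison of Dirichlet forms}
For a function $f$ on $I_n$, put
$$\|f\|^2=\sum_k\pi_n(k)f(k)^2,\qquad\cD(f)=\sum_{k,k+1\in I_n}J_n(k)(f(k+1)-f(k))^2.$$
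The map $\iota f=f(N)\1_{N\in I_n}$ is an isometry into $L^2(\Prob)$, whose norm we also denote by $\|\cdot\|$.

\begin{prop}\label{compare}
There are linear maps $F\mapsto\mathsf PF$ and $f\mapsto\mathsf Lf$ such that, uniformly in $F$ and $f$,
\begin{align}
\|F-\iota\mathsf PF\|^2&\le\eta_n\big(\|F\|^2+e^{bnd}\cE(F)\big),&\cD(\mathsf PF)&\le(1+o(1))\,\cE(F),\label{P}\\
\|\mathsf Lf-\iota f\|^2&\le\eta_n\big(\|f\|^2+e^{bnd}\cD(f)\big),&\cE(\mathsf Lf)&\le(1+o(1))\,\cD(f).\label{L}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1: mixing at fixed particle numbers.}
Define $f=\mathsf PF$ by $f(k)=\E[F\mid\mathcal X_k]$, and let $v_k=\E[(F-f(k))^2\1_{\mathcal X_k}]$. For each $X$, the probability that $\dist(X,Y)<e^{-C_2M}$ is at most $Cn^4e^{-2M}=o(\Prob(\mathcal X_k))$. Hence
$$2\,\Prob(\mathcal X_k)\,v_k\le\iint_{\mathcal X_k^2\cap\,\mathcal C_{C_2M}}(F(X)-F(Y))^2\,d\Prob\,d\Prob+o(\Prob(\mathcal X_k))\,v_k.$$
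By Proposition \ref{flow} and Lemma \ref{lower},
\begin{equation}\label{sector}
\sum_{k\in I_n}v_k\le e^{o(n)}\cE(F).
\end{equation}
Also, $\E[(\iota f)^2\1_{\mathcal X^c}]\le e^{-cM}\|f\|^2$ and $\|f\|\le2\|F\|$. Together with \eqref{h3}, this proves the first inequality in \eqref{P}.

\emph{Step 2: the lower bound for the flux.}
By (P2), we can choose $\delta>0$ and then shrink $\Gamma'$ so that the following holds. The function $t\mapsto\zeta(p+t\nn)$ is uniformly concave for $p\in\Gamma'$ and $|t|\le2\delta$. Moreover, the sets
$$E_0=\{p-t\nn:p\in\Gamma',\ \delta\le t\le2\delta\},\qquad E_1=\{p+t\nn:p\in\Gamma',\ \delta\le t\le2\delta\}$$
are compact subsets of the components of $\{\zeta<d\}$ containing $S_0$ and $S_1$, respectively, and they stay away from $S$. Thus $\Xi\le d-c$ on $E_i\times S_i$.

Let $Z$ be typical with $N(Z)=k$, where $k,k+1\in I_n$. Near $\Gamma$ the function $U_Z$ is harmonic and $O(M)$, so its gradient is $O(M)$. Laplace's method gives, uniformly for $p\in\Gamma'$,
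$$\int_{-2\delta}^{2\delta}e^{b\Phi_Z(p+t\nn)}\,dt=(1+o(1))\,e^{b\Phi_Z(p)}\sqrt{\frac{2\pi}{bn\kappa(p)}}.$$
The same holds if we insert the Jacobian $1+O(t)$ of the coordinates $(p,t)$, or its inverse. Applying the Cauchy--Schwarz inequality on each normal segment, we get
$$D_Z\ge\frac{1-o(1)}\pi\int_{\Gamma'}e^{-b\Phi_Z(p)}\sqrt{\frac{bn\kappa(p)}{2\pi}}\;\frac1\delta\int_\delta^{2\delta}\big(F_Z(p-t\nn)-F_Z(p+t\nn)\big)^2\,dt\,|dp|.$$
Now use the inequality $(\alpha+\alpha')^2\ge(1-\frac1n)\alpha^2-n\alpha'^2$, together with $e^{-b\Phi_Z(p)}\le e^{-bnd+CM}$. This yields
\begin{equation}\label{DZ}
D_Z\ge(1-o(1))\,j_Z\,(f(k+1)-f(k))^2-e^{-bnd+CM}\sum_{i=0}^1\int_{E_i}(F_Z-f(k+1-i))^2\,dA.
\end{equation}

To bound the last term, fix $y_i\in S_i$. Let $E_i'$ be the set of points $y$ with $|y-y_i|\le1/n$ and $\dist(y,Z)\ge n^{-3}$. This set has area at least $cn^{-2}$. For $y\in E_i'$ we have $Z\cup y\in\mathcal X_{k+1-i}$ and $\Phi_Z(y)\le CM$. By Lemma \ref{jump},
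$$\int_{E_i}(F_Z-f(k+1-i))^2\,dA\le e^{bn(d-c)}D_Z+e^{CM}\int_{E_i'}(F_Z-f(k+1-i))^2e^{-b\Phi_Z}\,dA.$$
Insert this in \eqref{DZ}, integrate with respect to $\mu$ and sum over $k$. By \eqref{flux2} and \eqref{sector}, we obtain $\cE(F)\ge(1-o(1))\cD(f)-e^{-cn}\cE(F)$. This completes the proof of \eqref{P}.

\emph{Step 3: a test function.}
Extend $\kappa$ from $\Gamma'$ to a smooth positive function on $\Gamma$. Let $\Psi$ be the continuous function which equals $1$ for $s\le-n^{1/10}$, equals $0$ for $s\ge n^{1/10}$, and has derivative proportional to $e^{-s^2/2}$ in between. Near $\Gamma$ put $\omega(p+t\nn)=\Psi(t\sqrt{bn\kappa(p)})$. Elsewhere let $\omega=1$ inside $\Gamma$ and $\omega=0$ outside. Then $\nabla\omega$ is supported where $t=O(n^{-2/5})$, and there
$$|\nabla\omega|^2\le(1+o(1))\,\frac{bn\kappa(p)}{2\pi}\,e^{-bn\kappa(p)t^2}.$$
For $p\in\Gamma'$ and such $t$, we have $n\zeta(p+t\nn)=n\zeta(p)-\frac12n\kappa(p)t^2+o(1)$. For $p\notin\Gamma'$ we have $\zeta\ge d+c$.

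Extend $f$ to $\R$ by linear interpolation, and by constants beyond the ends of $I_n$. Put
$$\mathsf Lf=f\Big(\sum_j\omega(z_j)\Big).$$
If $Z$ is typical and $N(Z)=k$, then $\nabla(\mathsf Lf)_Z=(f(k+1)-f(k))\nabla\omega$, and $U_Z$ varies by $o(1)$ along the normal segments in the support of $\nabla\omega$. Integrating in $t$, we find that the part of $D_Z$ coming from $\Gamma'$ is at most $(1+o(1))\,j_Z\,(f(k+1)-f(k))^2$.

By Lemma \ref{basic}(c) and \eqref{atyp}, the rest of $\Gamma$ and the atypical $Z$ contribute at most
$$e^{-bnd-cM}\max_k(f(k+1)-f(k))^2$$
to $\cE(\mathsf Lf)$. This is $o(\cD(f))$ by Lemma \ref{lower}, which proves the second inequality in \eqref{L}.

Finally, $\mathsf Lf=\iota f$ on $\mathcal X$. Applying \eqref{h3} to $\mathsf Lf$ gives the first inequality in \eqref{L}.
\end{proof}

\subsection{Conclusion of the proof}
Consider a subspace on which the Rayleigh quotient of $\cE$ is at most $2n^ae^{-bnd}$. By \eqref{P}, the map $\mathsf P$ preserves norms on it up to a factor $1+o(1)$, and it increases the Dirichlet form by at most such a factor. The same holds for $\mathsf L$, with the roles of $\cE$ and $\cD$ interchanged. The min-max principle now gives part (i) of Theorem \ref{sharp}.

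By the upper bound in Theorem \ref{main}, part (i) applies to $j=1$. Also, $\Lambda_{n,1}\ge|I_n|^{-1}\min_kJ_n(k)$, so Lemma \ref{lower} shows that $\log\lambda_n=-bnd+O(\log^5n)$.

To prove (ii), let $\mathcal L$ and $\mathcal A$ be the nonnegative operators associated with $\cE$ and $\cD$, and let $\|g\|\le1$. The elements $F_*=(1+T_n\mathcal L)^{-1}\iota g$ and $f_*=(1+T_n\mathcal A)^{-1}g$ minimize, respectively,
$$\mathcal Q(F)=\|F-\iota g\|^2+T_n\cE(F),\qquad\mathcal Q'(f)=\|f-g\|^2+T_n\cD(f).$$
Both minima are at most $1$, so $e^{bnd}\cE(F_*)$ and $e^{bnd}\cD(f_*)$ are at most $n^a$. Proposition \ref{compare} extends by continuity to the domain of the closed form, and it gives
$$\mathcal Q'(\mathsf PF_*)\le\mathcal Q(F_*)+o(1)\le\mathcal Q(\mathsf Lf_*)+o(1)\le\mathcal Q'(f_*)+o(1).$$
Since $\mathcal Q'(f)\ge\mathcal Q'(f_*)+\|f-f_*\|^2$, we conclude that $\|F_*-\iota f_*\|=o(1)$. Thus
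$$(1+T_n\mathcal L)^{-1}\iota-\iota(1+T_n\mathcal A)^{-1}\to0$$
in operator norm. The same then holds for polynomials in the resolvents. By Weierstrass' theorem, $e^{-tT_n\mathcal L}\iota-\iota e^{-tT_n\mathcal A}\to0$ in norm for each $t>0$. Multiplication by a function of $N$ commutes with $\iota$, and $\Prob(N\in I_n)\to1$. Part (ii) follows from the Markov property. \qed

\section{The radial case}\label{pfradial}

We now prove Theorem \ref{radial}. Write $m=\lfloor Bn/2\rfloor$ and $x=x_n$.

By Kostlan's theorem \cite{Ko,CP}, the set of moduli $\{|z_j|\}$ has the law of $n$ independent variables with densities $2r^{2j+1}e^{-nq(r)}/h_j$, $0\le j<n$, where $h_j$ is the normalizing constant. Let $\xi_j$ be the indicator that the $j$th variable is less than $r_*$. Then $N=\sum\xi_j$ in law, and for $p\in\Gamma$
\begin{equation}\label{Rrad}
R_n(p;k)=\sum_j\frac{r_*^{2j}e^{-nq(r_*)}}{h_j}\,\mathbb P\Big(\sum_{i\ne j}\xi_i=k\Big).
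\end{equation}

Put $j=m+l$ and $s=l-x$. Then $r^{2j}e^{-nq(r)}=e^{-nA}r^{2s}e^{-n\tilde\zeta(r)}$, where $\tilde\zeta=q-A-B\log r$. Since $\check Q$ is convex in $\log r$, the function $\tilde\zeta$ is nonnegative. It vanishes only at $r_1$ and $r_2$, where $\tilde\zeta''=4\Delta Q$. For $|l|\le L:=\log^6n$, Laplace's method gives the following formulas, each with relative error $O(n^{-1/3})$:
$$\frac{\mathbb P(\xi_j=1)}{\mathbb P(\xi_j=0)}\sim w_l:=\sqrt{\frac{\Delta Q(r_2)}{\Delta Q(r_1)}}\Big(\frac{r_1}{r_2}\Big)^{2s+1}=w_0\varrho^l,$$
$$\frac{r_*^{2j}e^{-nq(r_*)}}{h_j}\sim\frac{a_nv^l}{1+w_l},\qquad a_n:=\sqrt{\frac n{2\pi}}\,e^{-nd}\,\frac{\sqrt{\Delta Q(r_2)}}{r_2}\,v^{-x}.$$

For all $j$ we have $h_j\ge cn^{-1}e^{-nA}\max(r_1^{2s},r_2^{2s})$. So for $|l|>L$,
$$\mathbb P(\xi_j\ne\1_{l<0})\le Cne^{-c|l|},\qquad r_*^{2j}e^{-nq(r_*)}/h_j\le Cne^{-nd-c|l|}.$$
Both $\pi_n$ and \eqref{Rrad} are sums of products of positive terms. We may therefore compute them in the limiting model, in which $l$ runs over $\Z$ and the relations $\sim$ are equalities. This causes a relative error $O(Ln^{-1/3})$, and additive errors $e^{-cL}$ and $e^{-nd-cL}$, respectively.

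Let $\Theta(t)=\sum_{k\in\Z}\varrho^{k(k-1)/2}t^k$. Jacobi's triple product formula and Ramanujan's ${}_1\psi_1$ summation \cite[Sections 1.6 and 5.2]{GR} state that, for $t>0$ and $\varrho<v<1$,
$$\Theta(t)=(\varrho)_\infty(-t)_\infty(-\varrho/t)_\infty,\qquad\sum_{l\in\Z}\frac{v^l}{1+t\varrho^l}=C_*\frac{\Theta(tv)}{\Theta(t)},\qquad C_*:=\frac{(\varrho)_\infty^2}{(v)_\infty(\varrho/v)_\infty}.$$
In the limiting model, the first formula shows that $N-m$ has generating function $\Theta(tw_0)/\Theta(w_0)$. We denote its coefficients by $\pi(k)$. Omitting $\xi_j$ multiplies the generating function by $(1+w_l)/(1+tw_l)$. So the generating function of $R_n(p;m+k)$ is
$$\frac{\Theta(tw_0)}{\Theta(w_0)}\sum_{l\in\Z}\frac{a_nv^l}{1+tw_0\varrho^l}=a_nC_*\frac{\Theta(tw_0v)}{\Theta(w_0)}=a_nC_*\sum_kv^k\pi(k)\,t^k.$$

For $m+k\in I_n$ we have $\pi(k)\ge e^{-C\log^4n}$, so the additive errors are negligible. Since $\kappa=4|\Delta Q(r_*)|$, formula \eqref{flux} gives, uniformly on $I_n$,
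$$\pi_n(m+k)=(1+o(1))\,\pi(k),\qquad J_n(m+k)=(1+o(1))\,\eps_n\,\frac{\sqrt{\Delta Q(r_2)}}{r_2}\,v^{k-x}\,\pi(k).$$
As $\pi(k+1)/\pi(k)=w_k$, the rates of $\mathcal N_n-m$ are $(1+o(1))\eps_n$ times the rates \eqref{chain}.

It remains to remove the restriction to $I_n$. As $k\to+\infty$, the ratio $\pi(k)/\pi(k-1)$ tends to $0$ and the downward rate tends to $\infty$. The corresponding statements hold as $k\to-\infty$. From $f(k)^2\le2(f(k)-f(k\mp1))^2+2f(k\mp1)^2$ we deduce that
$$\sum_{|k|>k_1}\pi(k)f(k)^2\le o(1)\Big(\sum_k\pi(k)f(k)^2+\cD_\infty(f)\Big)\qquad\text{as }k_1\to\infty,$$
where $\cD_\infty$ is the Dirichlet form of \eqref{chain}. This is uniform in $x\in[0,1]$, and it holds equally for the chain restricted to a large interval. Hence \eqref{chain} has discrete spectrum. Restricting functions to the interval, and extending them by constants, we see from the min-max principle that $\Lambda_{n,j}=(1+o(1))\eps_n\Lambda_j(x_n)$.

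The chain \eqref{chain} does not explode, since its mean jump rate under $\pi$ is finite. So convergence of the rates and of the invariant laws implies convergence of the finite-dimensional distributions. Theorem \ref{radial} now follows from Theorem \ref{sharp}. \qed

\begin{thebibliography}{99}

\bibitem{AS} Ageev, A.A., Sviridenko, M.I., \textit{Pipage rounding: a new method of constructing algorithms with proven performance guarantee}, J. Comb. Optim. \textbf{8} (2004), 307--328.

\bibitem{Am} Ameur, Y., \textit{A localization theorem for the planar Coulomb gas in an external field}, Electron. J. Probab. \textbf{26} (2021).

\bibitem{ACC} Ameur, Y., Charlier, C., Cronvall, J., \textit{The two-dimensional Coulomb gas: fluctuations through a spectral gap}, arXiv:2210.13959.

\bibitem{AC} Ameur, Y., Cronvall, J., \textit{On fluctuations of Coulomb systems and universality of the Heine distribution}, arXiv:2411.10288.

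\bibitem{ALOV} Anari, N., Liu, K., Oveis Gharan, S., Vinzant, C., \textit{Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid}, Ann. of Math. \textbf{199} (2024), 259--299.

\bibitem{BM} Becker, S., Menegaki, A., \textit{Spectral gaps for mean-field Coulomb gases}, arXiv:2608.21215.

\bibitem{BL} Beltr\'an, J., Landim, C., \textit{Tunneling and metastability of continuous time Markov chains}, J. Stat. Phys. \textbf{140} (2010), 1065--1114.

\bibitem{BCF} Bolley, F., Chafa\"i, D., Fontbona, J., \textit{Dynamics of a planar Coulomb gas}, Ann. Appl. Probab. \textbf{28} (2018), 3152--3183.

\bibitem{BDE} Bonnet, G., David, F., Eynard, B., \textit{Breakdown of universality in multi-cut matrix models}, J. Phys. A \textbf{33} (2000), 6739--6768.

\bibitem{BEGK} Bovier, A., Eckhoff, M., Gayrard, V., Klein, M., \textit{Metastability in reversible diffusion processes I}, J. Eur. Math. Soc. \textbf{6} (2004), 399--424.

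\bibitem{Ch} Chafa\"i, D., \textit{An optimal Poincar\'e inequality for the complex Ginibre log-gas}, arXiv:2608.19358.

\bibitem{CP} Chafa\"i, D., P\'ech\'e, S., \textit{A note on the second order universality at the edge of Coulomb gases on the plane}, J. Stat. Phys. \textbf{156} (2014), 368--383.

\bibitem{Da} David, F., \textit{Phases of the large-$N$ matrix model and non-perturbative effects in 2D gravity}, Nuclear Phys. B \textbf{348} (1991), 507--524.

\bibitem{GR} Gasper, G., Rahman, M., \textit{Basic hypergeometric series}, Second Edition, Cambridge University Press 2004.

\bibitem{HM} Hedenmalm, H., Makarov, N., \textit{Coulomb gas ensembles and Laplacian growth}, Proc. London Math. Soc. \textbf{106} (2013), 859--907.

\bibitem{HKS} Holley, R.A., Kusuoka, S., Stroock, D.W., \textit{Asymptotics of the spectral gap with applications to the theory of simulated annealing}, J. Funct. Anal. \textbf{83} (1989), 333--347.

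\bibitem{JS} Jerrum, M., Sinclair, A., \textit{Approximating the permanent}, SIAM J. Comput. \textbf{18} (1989), 1149--1178.

\bibitem{KO} Kaufman, T., Oppenheim, I., \textit{High order random walks: beyond spectral gap}, Combinatorica \textbf{40} (2020), 245--281.

\bibitem{Ko} Kostlan, E., \textit{On the spectra of Gaussian matrices}, Linear Algebra Appl. \textbf{162--164} (1992), 385--388.

\bibitem{LM} Lu, Y., Mattingly, J.C., \textit{Geometric ergodicity of Langevin dynamics with Coulomb interactions}, Nonlinearity \textbf{33} (2020), 675--699.

\bibitem{Ma} Martinelli, F., \textit{Lectures on Glauber dynamics for discrete spin models}, Lecture Notes in Math. \textbf{1717}, Springer 1999, 93--191.

\bibitem{Oh} Ohsawa, T., \textit{On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 265--275.

\bibitem{Op} Oppenheim, I., \textit{Local spectral expansion approach to high dimensional expanders I}, Discrete Comput. Geom. \textbf{59} (2018), 293--330.

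\bibitem{Ro} Rosenzweig, M., \textit{Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale}, arXiv:2608.24863.

\bibitem{ST} Saff, E.B., Totik, V., \textit{Logarithmic potentials with external fields}, Springer 1997.

\bibitem{Sc} Schoenberg, I.J., \textit{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. \textbf{44} (1938), 522--536.

\end{thebibliography}
\end{document}
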